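# The Krylov–Safonov theorem for local and nonlocal Hörmander operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nondivergence operators of order $\alpha\in(0,2]$ built on an arbitrary system of Hörmander vector fields with drift. The coefficients are only measurable in the space variable. We prove higher integrability of adjoint solutions (Krylov's estimate), an Aleksandrov maximum principle and interior Hölder estimates. For $\alpha=2$ we also prove the Harnack inequality. In particular, the Krylov–Safonov theorem holds on the Heisenberg group and on every Carnot group, for every ellipticity ratio.

## 1. Introduction

Hörmander's theorem [H] says that brackets of vector fields produce regularity. Hao, Peng and Zhang [HPZ] proved a version for jump processes with smooth coefficients, motivated by the Boltzmann equation. Nonlinear problems require estimates that do not depend on any regularity of the coefficients. We prove such estimates under the bracket condition alone.

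### 1.1 Results

Let $X_0,\dots,X_m$ be smooth vector fields on $\mathbb R^n$, and let $\Omega$ be a bounded open set with $|\partial\Omega|=0$. Assume that **the fields and their iterated brackets span $\mathbb R^n$ at every point of $\overline\Omega$**. Time may be one of the variables, with $\partial_t$ included in $X_0$. Put $X_\theta=\sum_{i=1}^m\theta_iX_i$. We assume that the fields $X_\theta$ are complete, which is no restriction when $\alpha=2$.

For $\alpha=2$ let
$$Lu=X_0u+\sum_{i,j=1}^m a_{ij}(x)X_iX_ju,\qquad a=a^{\mathsf T}\text{ Borel},\quad 0<\lambda I\le a\le\Lambda I. \tag{1.1}$$
For $0<\alpha<2$, fix a finite measure $\nu$ on $S^{m-1}$, possibly singular, whose support spans $\mathbb R^m$. Let
$$Lu(x)=X_0u(x)+\int\!\!\int_0^1\big[u(e^{tX_\theta}x)+u(e^{-tX_\theta}x)-2u(x)\big]\,a(x,\theta,t)\,\frac{dt}{t^{1+\alpha}}\,\nu(d\theta), \tag{1.2}$$
where $a$ is Borel and, for some $\beta>0$,
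$$0<\lambda\le a\le\Lambda,\qquad |a(x,\theta,t)-a(x,\theta,0)|\le\Lambda t^\beta. \tag{1.3}$$
No regularity in $x$ or $\theta$ is assumed.

All constants and exponents may depend on the fields and on $\Omega,\alpha,\nu,\lambda,\Lambda,\beta$. **They do not otherwise depend on $a$.** There are $p>1$, with conjugate exponent $q<\infty$, and $\gamma>0$ such that the following theorems hold.

**Theorem A (adjoint solutions).** Let $\mu\ge0$ be a finite measure on $\mathbb R^n$ with $|\int L\varphi\,d\mu|\le M\|\varphi\|_\infty$ for all $\varphi\in C^2_c(\Omega)$. Then $\mu$ has a density in $\Omega$, and for compact $K\subset\Omega$,
$$\|\mu\|_{L^p(K)}\le C_K\big(M+\mu(\mathbb R^n)\big).$$

**Theorem B (Aleksandrov and Hölder estimates).** Let $u\in C_b^2(\mathbb R^n)$.

1. If some $w\in C_b^2(\mathbb R^n)$ satisfies $Lw\ge1$ in $\Omega$, then
$$\sup_\Omega u\le\sup_{\Omega^c}u+C(1+\|w\|_\infty)\|(Lu)^-\|_{L^q(\Omega)}.$$
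For $\alpha=2$, the set $\Omega^c$ can be replaced by $\partial\Omega$.
2. For compact $K\subset\Omega$,
$$\|u\|_{C^\gamma(K)}\le C_K\big(\|u\|_\infty+\|Lu\|_{L^q(\Omega)}\big).$$

For evolution equations one can take $w$ to be the time variable. For (1.1) on a Carnot group with $X_0=0$, one can take $w=x_1^2/(2\lambda)$ near $\overline\Omega$.

**Theorem C (Harnack inequality).** Let $\alpha=2$ and $x_0\in\Omega$. Let $\mathcal A$ be the closure in $\Omega$ of the set of points reachable from $x_0$ within $\Omega$ by concatenating integral curves of $X_0,\pm X_1,\dots,\pm X_m$. For compact $K\subset\operatorname{int}\mathcal A$ and $0\le u\in C^2(\overline\Omega)$,
$$\sup_Ku\le C_{K,x_0}\big(u(x_0)+\|Lu\|_{L^q(\Omega)}\big).$$

Theorems A and B(2) are unaffected by adding further jumps of bounded total rate, since these define an operator bounded on $L^\infty$. Here are three consequences.

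* **Carnot groups.** Let $X_1,\dots,X_m$ be a basis of the first layer. Every nonnegative $C^2$ solution of $\sum a_{ij}X_iX_ju=0$ in a Carnot–Carathéodory ball $B_{4r}$ satisfies
$$\sup_{B_r}u\le C\inf_{B_r}u,$$
where $C$ depends only on the group, the basis and $\Lambda/\lambda$. This follows from Theorem C, Chow's theorem, translation and dilation.
* **Nonlocal kinetic equations.** Theorems A and B(2) apply to the operator of [HPZ],
$$\pm\partial_tu+v\cdot\nabla_xu+b\cdot\nabla_vu+\mathrm{p.v.}\!\int\big(u(v+z)-u(v)\big)\frac{\kappa(t,x,v,z)}{|z|^{d+\alpha}}\,dz.$$
Here $b$ is smooth, and $\kappa\asymp1$ is even and uniformly Hölder in $z$ but only measurable in $(t,x,v)$.
* **Krylov's estimate.** Let $\xi_s$ solve the martingale problem for (1.1) or (1.2), with arbitrary progressively measurable coefficients obeying the stated bounds. Then
$$\mathbb E\int_0^\infty e^{-s}|f(\xi_s)|\,ds\le C_K\|f\|_q\qquad\text{if }\operatorname{supp}f\subset K.$$
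Apply Theorem A to $\mu=\mathbb E\int_0^\infty e^{-s}\delta_{\xi_s}ds$, taking for $a$ the conditional expectation of the coefficient given the position.

### 1.2 Previous results

The uniformly elliptic and parabolic cases are due to Aleksandrov, Krylov and Krylov–Safonov [KS].

On Heisenberg and H-type groups, the Harnack inequality was known under a Cordes–Landis restriction on the coefficients [GTo, T], and for continuous symplectic matrices on the Heisenberg group [AGT]. For general Hörmander fields it was known for Hölder coefficients [BBLU]. No Aleksandrov exponent below the homogeneous dimension works for all ellipticity ratios [DGN].

The strongest result I know for measurable coefficients dates from September 2026. It concerns the second-order kinetic operator $\partial_t+v\cdot\nabla_x+a:\nabla_v^2$, and appears in Hao–Zhang [HZ] and in [LMMNSZ], which expounds a proof found by the AI system Astra. That proof uses an explicit Gaussian flow whose commutator with the transport term can be computed. The note [LMMNSZ] describes the extension of Krylov–Safonov theory to equations of Hörmander type as a long-standing problem. It also refers to online material that I have not been able to consult.

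For nondegenerate nonlocal operators, Hölder estimates are in [BL, CS], and an Aleksandrov estimate for special kernels is in [GS]. The nonlocal kinetic Hölder estimate of [IS] needs a divergence-type cancellation condition.

To my knowledge, Theorems A–C are new already on the first Heisenberg group, and Theorems A and B are new already for the nonlocal kinetic operator.

The exponents obtained are not sharp, and Theorems B and C are a priori estimates. I do not treat kernels that violate (1.3). Integral Aleksandrov estimates can fail for nonlocal operators [JX], and the Harnack inequality fails for nonlocal kinetic equations [KW].

### 1.3 Method

We smooth $\mu$ and $a\mu$ at scale $r_k$, obtaining $f_k$ and $a_kf_k$. As in [HZ, LMMNSZ], convexity of $|af|^2/f$ controls the oscillation of $a_k$, summed over all scales. There are three new points.

1. The smoothing need not commute with $L$, even approximately. We freeze the coefficient on each ball, in the spirit of [DR], and use only a Doeblin estimate for the frozen operator.
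2. All errors, including long jumps, are charged to Jensen gaps at other scales.
3. For a general drift, the flow line of $X_0$ may lie on the boundary of the reachable set, so the usual stacked cylinders are unavailable. A porosity argument replaces them (Lemma 6.2).

## 2. Lifting and geometry

By the Motzkin–Wasow lemma [GT, Lemma 17.13], after changing $\lambda$ and $\Lambda$ we can write (1.1) as $X_0+\int a(x,\theta)X_\theta^2\,\nu(d\theta)$. Here $\nu$ has finite, spanning support, and $a$ is Borel with $\lambda\le a\le\Lambda$. We use this form from now on. Statements about jumps are void when $\alpha=2$.

For $\alpha<2$ put $a(x,\theta)=a(x,\theta,0)$. Call $\ell=t^{\alpha/2}$ the *length* of the jump $e^{\pm tX_\theta}$, so that $dt/t^{1+\alpha}=(2/\alpha)\,d\ell/\ell^3$. Define
$$D^\ell_\theta u=\int_0^{\ell^{2/\alpha}}\big[u\circ e^{tX_\theta}+u\circ e^{-tX_\theta}-2u\big]\frac{dt}{t^{1+\alpha}},\qquad L_b^\ell=X_0+\int b\,D_\theta^\ell\,\nu(d\theta),$$
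with $D_\theta^\ell=X_\theta^2$ if $\alpha=2$.

### 2.1 A volume-preserving free lift

Fix $o\in\overline\Omega$. We add variables and extend the fields so that they project onto the original ones. Then $L(u\circ\mathrm{pr})=(Lu)\circ\mathrm{pr}$.

First add a variable $y$, replace each $X_i$ by $X_i-y(\operatorname{div}X_i)\partial_y$, and adjoin $X_{m+1}=\partial_y$. Add to $\nu$ an atom in the new direction, with coefficient $\lambda$, and rename $m+1$ as $m$. The fields are now divergence free and still satisfy Hörmander's condition.

Next we perform the Rothschild–Stein lifting [RS], following [HM]. Let $\mathfrak f$ be the free Lie algebra on $x_0,\dots,x_m$. Give $x_0$ weight $2$ and the other generators weight $2/\alpha\ge1$. Choose $w_*\ge\max(2,2/\alpha)$ so that evaluation at $o$ maps $\mathfrak f_{\le w_*}$ onto the tangent space.

If this map has a kernel, take a nonzero element $P$ of the kernel whose top weight $w$ is minimal. In the free associative algebra write $P=\sum P_ix_i$, with some $P_j\neq0$. By the Poincaré–Birkhoff–Witt theorem, $P_j$ is a combination of ordered monomials in a basis of $\mathfrak f_{<w}$. The fields of that basis are independent at $o$, so $P_j(X)$ has nonzero principal symbol there. Choose a polynomial $h$ with $P_j(X)h(o)\neq0$, add a new variable $y$, and replace $X_j$ by $X_j+h\partial_y$. Now $P$ evaluates to a nonzero multiple of $\partial_y$, so evaluation is onto in one more dimension. The fields remain divergence free, and the $X_\theta$ remain complete.

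After finitely many steps we are in $\mathbb R^N$, where $N=\dim\mathfrak f_{\le w_*}$. A homogeneous basis of $\mathfrak f_{\le w_*}$ containing the generators gives a divergence-free frame $Z_I$, with weights $w_I$, on a neighbourhood $\mathcal V'$ of $o$. Fix a neighbourhood $\mathcal V\Subset\mathcal V'$ of $o$. Centres will lie near $\mathcal V$, and radii will be so small that all balls lie in $\mathcal V'$. We work in the lifted space unless stated otherwise.

### 2.2 Charts

Let $d(x,y)$ be the infimum of those $r$ for which $x$ and $y$ are joined in unit time by a path with velocity $\sum h_IZ_I$, $|h_I|\le r^{w_I}$ (cf. [NSW]). Since $w_I\ge1$, this is a metric, and $c|x-y|\le d(x,y)\le C|x-y|^{1/w_*}$. Its balls are denoted $B(x,r)$. A jump of length $\ell$ moves a point by at most $\ell$.

Put $Q=\sum w_I$ and $Z_I^r=r^{w_I}Z_I$. Let $\|v\|_{r,j}$ be the largest sup norm of $v$ and its derivatives of order at most $j$ along the $Z_I^r$. Then
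$$\operatorname{Lip}_d v\le Cr^{-1}\|v\|_{r,1},\qquad |Lv|\le Cr^{-2}\|v\|_{r,2}.$$

Let $G\cong\mathbb R^N$ be the group with Lie algebra $\mathfrak f/\mathfrak f_{>w_*}$, in exponential coordinates. It has left-invariant fields $Y_I$ and dilations. The same definition gives a left-invariant homogeneous metric $d_G$. Write $|\xi|=d_G(0,\xi)$ and $G_R=\{|\xi|<R\}$. Let $\mathcal L_b^R$, for $R\le\infty$, be the analogue of $L_b^R$ on $G$. Set
$$\Phi_{x,r}(\xi)=T_{r,\xi}\,x=\exp\Big(\sum\xi_IZ_I^r\Big)x .$$
The map $T_{r,\xi}$ preserves volume, and its inverse is $T_{r,-\xi}$.

**Lemma 2.1.** There is $\delta>0$ with the following property. For fixed $R,j$ and small $r$, the map $\Phi_{x,r}$ is a diffeomorphism on $G_R$. Uniformly in $x$, in $C^j(G_R)$,
$$\Phi_{x,r}^*Z_I^r=Y_I+O(r^\delta),\qquad |\det D\Phi_{x,r}|=r^Q|\det Z(x)|\,(1+O(r^\delta)).$$
Moreover $B(x,cr)\subset\Phi_{x,r}(G_1)\subset B(x,Cr)$, and so $|B(x,r)|\asymp r^Q$.

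*Proof.* Write $[Z_I^r,Z_J^r]=\sum c_{IJ}^KZ_K^r$. If $w_I+w_J\le w_*$, the $c_{IJ}^K$ are the structure constants of $G$. Otherwise they are fixed smooth functions multiplied by $r^{w_I+w_J-w_K}=O(r^\delta)$.

Write $\partial_{\xi_I}[\Phi_{x,r}(t\xi)]=\sum_KM_I^K(t,\xi)Z_K^r$. The Maurer–Cartan equation gives
$$\partial_tM_I^K=\delta_I^K-\sum_{J,J'}c_{JJ'}^K(\Phi_{x,r}(t\xi))\,\xi_JM_I^{J'},\qquad M(0,\xi)=0.$$
This linear system is $O(r^\delta)$-close in $C^j$ to the corresponding system for $G$, whose solution has determinant $1$ at $t=1$. The two expansions follow. Injectivity follows from the inverse function theorem for $\Phi_{x,1}$.

A path with $|h_I|\le(cr)^{w_I}$ has speed $O(c)$ in the chart, which gives the first inclusion. The curve $t\mapsto\Phi_{x,r}(t\xi)$ gives the second. ∎

In particular, on a fixed $G_R$ the pullback of $d/r$ is small exactly when the Euclidean distance is small, uniformly in $x$ and $r$. We decrease $\delta$ so that $\delta\le\min(1,\beta)$.

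## 3. Constant coefficients on the group

Let $G'\subset G$ be the normal subgroup where the $Y_0$-coordinate vanishes. Its Lie algebra is generated by the elements $\operatorname{Ad}(e^{tY_0})Y_\theta$ with $t\in\mathbb R$ and $\theta\in\operatorname{supp}\nu$. By the maximal-rank argument in the proof of Chow's theorem, for either choice of sign some map
$$z\mapsto\prod_{j=1}^Je^{\pm t_jY_0}e^{z_jY_{\theta_j}}e^{\mp t_jY_0}\in G',\qquad\theta_j\in\operatorname{supp}\nu, \tag{3.1}$$
is a submersion at some point $z$. This means that a polynomial in $(t_j,z_j)$ does not vanish. We may therefore take $0<t_1<\dots<t_J<1$ and $z\in(1,2)^J$.

Let $\Sigma$ be the semigroup generated by $e^{tY_0}$, $t\ge0$, and $e^{zY_\theta}$, $z\in\mathbb R$, $\theta\in\operatorname{supp}\nu$. It is dilation invariant. Multiplying (3.1) on the right by $e^{tY_0}$, $t>1$, shows that **$\Sigma$ has nonempty interior**.

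**Lemma 3.1.** Given $C_1$, there are $C$ and $\gamma_0\in(0,1)$ with the following property. For $R\ge C_1$ and Borel $b:S^{m-1}\to[\lambda,\Lambda]$ there is a measure $W_b\ge0$ on $G_{CR}$, of mass at most $C$, depending measurably on $b\in L^2(\nu)$. Every $\hat\varphi\in C_c^3(G_{C_1})$ with mean zero and $\|\hat\varphi\|_{C^3}\le C_1$ can be written as
$$\hat\varphi=R^{-\gamma_0}\hat\psi-R\,\mathcal L_b^R\hat v,$$
where $\hat\psi$ and $\hat v$ have mean zero and $C^3$ norm at most $CR^C$, and $|\hat\psi|\,d\xi\le W_b$, $|\hat v|\,d\xi\le W_b$.

*Proof.* Let $\Gamma_t$ be the Lévy process on $G$ generated by the adjoint of $\mathcal L_b^\infty$, which is the same operator with $-Y_0$ in place of $Y_0$ [Hu]. Let $\kappa_T$ be its law at an independent exponential time $\tau$ of mean $T$. Then $\kappa_{t^2}$ is the dilate of $\kappa_1$ by $t$.

Dynkin's formula, applied to a cutoff at scale $R$, shows that the process leaves $G_R$ before $\tau$ with probability at most $CT/R^2$. The same bound holds for the probability of a jump longer than $R$. In particular, $\kappa_1$ has bounded first moment.

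*Step 1: there are $\varepsilon_0,c_0>0$, independent of $b$, such that $\kappa_1$ and $\delta_g*\kappa_1$ have common mass at least $c_0$ when $|g|\le\varepsilon_0$.*

Let $\alpha=2$. By Hörmander's theorem $\kappa_1$ is smooth away from the origin, and it has no atom because its $Y_0$-coordinate is $-\tau$. Thus $\kappa_1\in L^1$, and translation is continuous in $L^1$. Since $G$ is free nilpotent, the operators $\mathcal L_b$ are conjugate under a compact family of automorphisms. This gives uniformity in $b$.

Let $\alpha<2$. Apply the automorphism that fixes $Y_0$ and multiplies $Y_1,\dots,Y_m$ by $\varepsilon$. It multiplies $b$ by $\varepsilon^\alpha$. Split off an independent compound Poisson part with intensity $\lambda\varepsilon^\alpha|z|^{-1-\alpha}dz\,\nu(d\theta)$ on $1<|z|<2$. As $\varepsilon\to0$, the increments of the remaining process over times at most $2$ converge in probability to those of $e^{-tY_0}$, uniformly in $b$, by Dynkin's formula. Fix a small $\varepsilon$.

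Given $\tau\in(1,2)$, the following event has probability bounded below. The Poisson part jumps exactly $J$ times before $\tau$, with times and directions close to $(t_j,\theta_j)$, and the intervening increments are close to those of the drift. Condition on all these data except the $J$ jump sizes. The sizes have a density bounded below on $(1,2)^J$, and $\Gamma_\tau e^{\tau Y_0}$ is their image under a map that is $C^2$-close to (3.1). Its law therefore dominates a fixed multiple of Haar measure on a fixed open subset of $G'$. Integrating in $\tau$ gives the same property for $\kappa_1$ on $G$, which proves the claim.

*Step 2: for some $\gamma_1\in(0,1)$,*
$$\|\delta_g*\kappa_T-\kappa_T\|_{TV}\le C\big(|g|/\sqrt T\big)^{\gamma_1}. \tag{3.2}$$
By scaling, take $T=1$. Let $u(x)=\int F(xh)\kappa_1(dh)$ with $|F|\le1$. The resolvent identity gives
$$\Big|u(x)-\int u(xh)\,\kappa_{t^2}(dh)\Big|\le2t^2.$$
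Put $N_\varepsilon=\sup_{x,y}|u(x)-u(y)|/(\varepsilon+d_G(x,y)^{\gamma_1})$, which is finite. Given $x\ne y$, take $t=d_G(x,y)/\varepsilon_0$. Step 1 provides a coupling $(h,h')$ of $\kappa_1$ and the relevant translate with $\mathbb P(h\ne h')\le1-c_0$. Hence
$$\frac{|u(x)-u(y)|}{\varepsilon+d_G(x,y)^{\gamma_1}}\le C+N_\varepsilon\,\mathbb E\big[(1+d_G(h,h')/\varepsilon_0)^{\gamma_1};\,h\neq h'\big].$$
(For $t\ge1$ use $|u|\le1$.) By Hölder's inequality the expectation is at most $C^{\gamma_1}(1-c_0)^{1-\gamma_1}$, which is less than $1$ for small $\gamma_1$. So $N_\varepsilon\le C$, and (3.2) follows.

*Step 3.* Take $T=R$ and delete the jumps longer than $R$. Stop the process at $\tau$ or on leaving $G_R$, whichever comes first. Let $\pi$ be the law of the final position and $R\varpi$ the expected occupation measure. Then $\varpi$ has mass at most $1$, and $\|\pi-\kappa_R\|_{TV}\le C/R$. Dynkin's formula and left invariance give
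$$\hat\varphi*\pi-\hat\varphi=R\,\mathcal L_b^R(\hat\varphi*\varpi).$$
Take $\gamma_0=\gamma_1/2$, $\hat\psi=R^{\gamma_0}\hat\varphi*\pi$, $\hat v=\hat\varphi*\varpi$ and
$$W_b=C_1\int_{G_{C_1}}\big(R^{\gamma_0}|\delta_g*\pi-\pi|+\delta_g*\varpi\big)\,dg .$$
The domination holds because $\int\hat\varphi=0$, and the mass bound follows from (3.2). The $C^3$ bounds hold because the group law is polynomial. The law of the process depends continuously on $b$, which gives measurability. ∎

## 4. Higher integrability

Fix $r_0\le1$. Call a linear functional $\mathcal E$ on $C_c^2(\mathcal V')$ *negligible* if for each $r\le r_0$ there is a measure $\sigma_r\ge0$ of mass at most $C$ such that
$$r^2|\mathcal E(v)|\le(r/r_0)^\delta\,\|v\|_{r,2}\;\sigma_r\big(\{d(\cdot,\operatorname{supp}v)\le r\}\big). \tag{4.1}$$

For example, let $\mu'$ have bounded mass. Then $\iiint e_v(x,\theta,t)\,t^{-1-\alpha}dt\,d\nu\,d\mu'$ is negligible provided that
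$$\begin{aligned}|e_v|&\le C(\ell/r_0)^\delta\big(|v|+|v\circ e^{tX_\theta}|+|v\circ e^{-tX_\theta}|\big),\\ |e_v|&\le C(r/r_0)^\delta(\ell/r)^{4/\alpha}\|v\|_{r,2}\qquad\text{when }\ell\le r.\end{aligned} \tag{4.2}$$
Indeed, the range $\ell\le r$ contributes a bounded multiple of $\mu'$ to $\sigma_r$, since $4/\alpha>2$. The range $\ell>r$ contributes $\mu'$ and its images under the jumps, with weights $Cr^{2-\delta}\ell^{\delta-3}d\ell\,d\nu$ of bounded total mass.

**Proposition 4.1.** There are $p>1$, with $q\ge Q$, and $r_*>0$ such that the following holds for $r_0\le r_*$. If $\mu\ge0$ is supported in $\mathcal V$, has mass at most $1$, and $v\mapsto\langle Lv,\mu\rangle$ is negligible, then
$$\|\mu\|_{L^p}\le Cr_0^{-Q/q}.$$
The exponent $p$ does not depend on the constant in (4.1).

In the proof, $p\in(1,2)$ and a large number $R$ are chosen at the end. Constants $C$ depend on neither of them. Constants $C_R$ do not depend on $p$.

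### Step 1. Smoothing

Let $r_k=\rho^kr_0$. Take an even probability density $\eta\in C_c^\infty(G)$ that is positive on a large ball, and put
$$S_k\varphi(x)=\int\varphi(T_{r_k,\xi}x)\,\eta(\xi)\,d\xi .$$
This is a symmetric Markov operator. Its kernel is supported in $\{d<C_0r_k\}$ and is at least $cr_k^{-Q}$ on $\{d\le4r_k\}$. Fix $\rho\le1/2$ with $C_0\rho/(1-\rho)\le1$. For $h<l$, the kernel of $S_{h,l}=S_h\cdots S_{l-1}$ then satisfies
$$S_{h,l}(x,y)\ge cr_h^{-Q}\qquad\text{if }d(x,y)\le3r_h. \tag{4.3}$$

Let $T_j=T_{r_j,\xi_j}$, where the $\xi_j$ are independent with density $\eta$, and set
$$P_k(x,y)=\mathbb E\,S_k(x,T_{k+1}T_{k+2}\cdots y).$$
In the chart $\Phi_{x,r_k}$ we have $T_j=\mathrm{id}+O(\rho^{j-k})$ in $C^4$, so the infinite composition converges in $C^3$. Thus $P_k(x,\cdot)$ has integral $1$, is supported in $B(x,Cr_k)$, and satisfies $\|P_k(x,\cdot)\|_{r_k,3}\le Cr_k^{-Q}$. Also $P_k=S_kP_{k+1}$, and $P_k\sigma\to\sigma$ weakly for finite signed measures $\sigma$ on $\mathcal V$.

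For any constant $c$ we have $\langle\zeta,P_{j+1}\sigma-P_j\sigma\rangle=\langle\zeta-S_j\zeta,P_{j+1}\sigma-c\rangle$. So if $\zeta$ is supported in $B(x,r_h)$ and $l>h$, then
$$|\langle\zeta,\sigma-P_l\sigma\rangle|\le Cr_h^Q\,r_l\operatorname{Lip}_d\zeta\;\sum_{j>l}\rho^{j-l}\operatorname*{avg}_{B(x,2r_h)}|P_j\sigma-c|. \tag{4.4}$$

### Step 2. Energies

Put $f_k=P_k\mu$, $A_k(\cdot,\theta)=P_k(a(\cdot,\theta)\mu)$ and $a_k=A_k/f_k\in[\lambda,\Lambda]$, with $a_k=\lambda$ where $f_k=0$. Write $\|\cdot\|$ for the norm of $L^2(\nu)$ and let $H_k=f_k\|a_k\|^2$. Define
$$E_k=\int f_k^p,\qquad F_k=E_k+\iint A_k^p\,d\nu\,dx+\int H_k^p .$$
All three terms of $F_k$ are nondecreasing in $k$, by Jensen's inequality. Moreover,
$$F_k\le CE_k\le Cr_k^{-Q(p-1)}. \tag{4.5}$$

For $u,c\ge0$ let $\omega(u,c)=u^2(c+u)^{p-2}\le u^p$. This function is convex and increasing in $u$. It changes by a bounded factor when $u$ or $c$ does. Hence, for measures $\mathfrak m$ of bounded mass,
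$$\omega\Big(\int u\,d\mathfrak m,\,c\Big)\le C\int\omega(u,c)\,d\mathfrak m. \tag{4.6}$$
Also $\omega(|c-c'|,c)\asymp(c^{p/2}-c'^{p/2})^2$, and
$$\omega(u,c')\le CR\,\omega(u,c)+CR^{-1}(c^{p/2}-c'^{p/2})^2. \tag{4.7}$$
Indeed, the first term suffices if $c'\ge c/2$ or $u\ge c/R$, and the second suffices otherwise.

Taylor's formula gives
$$C^{-1}(p-1)(s^{p/2}-t^{p/2})^2\le s^p-t^p-pt^{p-1}(s-t)\le(p-1)t^{p-2}(s-t)^2. \tag{4.8}$$
We need three estimates for Jensen gaps.

**(a) Upper bound.** Let $O_k(x)$ be the oscillation of $f_{k+1}$ on $B(x,C_0r_k)$. Apply the upper bound in (4.8) with $s=f_{k+1}(y)$ and $t=f_k(x)+O_k(x)$, and integrate against $S_k(x,y)\,dy$. By convexity, the integral of the middle expression is at least $S_k(f_{k+1}^p)(x)-f_k(x)^p$. Therefore
$$E_{k+1}-E_k\le4(p-1)\int\omega(O_k,f_k). \tag{4.9}$$

**(b) Lower bound.** Let $g_j=P_j\sigma$ with $\sigma\ge0$. The lower bound in (4.8), together with (4.3), gives for $h<l$
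$$(p-1)\,r_h^{-Q}\iint_{d(y,z)\le3r_h}\big(g_l(y)^{p/2}-g_h(z)^{p/2}\big)^2\,dy\,dz\le C\int(g_l^p-g_h^p). \tag{4.10}$$
Call a positive kernel $\mathcal K$ *$h$-admissible* if $\mathcal K(x,\cdot)$ is supported in $B(x,2r_h)$ and has mass at most $C$, and $\int\mathcal K(x,\cdot)\,dx$ is at most $C$ times Lebesgue measure. For such a kernel and $h<k\le l$,
$$(p-1)\int\omega\Big(\int|g_l(y)-g_k(x)|\,\mathcal K(x,dy),\;g_k(x)\Big)dx\le C\int(g_l^p-g_h^p). \tag{4.11}$$
To see this, use (4.6). Then compare both $g_l(y)^{p/2}$ and $g_k(x)^{p/2}$ with $g_h(z)^{p/2}$, average over $z\in B(x,r_h)$, and apply (4.10) twice.

**(c) The coefficient.** For $i<j$ put
$$\Theta_{ij}(z)=\int S_{i,j}(z,y)\,f_j(y)\,\|a_j(y)-a_i(z)\|\,dy.$$
The same integral with the norm squared equals $(S_{i,j}H_j-H_i)(z)$. Cauchy–Schwarz, the bound $f_i\le CH_i$ and convexity now give
$$\omega(\Theta_{ij},f_i)\le f_i^{p-1}(S_{i,j}H_j-H_i)\le C\big(S_{i,j}(H_j^p)-H_i^p\big).$$
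Consequently
$$\int\omega(\Theta_{ij},f_i)\le C(F_j-F_i). \tag{4.12}$$
Unlike (4.11), this estimate has no factor $p-1$ on the left. That is the source of the gain.

### Step 3. Freezing the coefficient

By (1.3) and (4.2), the functional $v\mapsto\langle L_a^{r_1}v,\mu\rangle$ is also negligible.

Let $k\ge k_R$, with $k_R$ large, and put $r=r_k$. Fix $x$ and $y_1,y_2\in B(x,C_0r)$, and let $\varphi=P_{k+1}(y_1,\cdot)-P_{k+1}(y_2,\cdot)$. Then $O_k(x)$ is the supremum of $|\langle\varphi,\mu\rangle|$ over $y_1,y_2$.

Transfer functions between the space and $G$ as densities, that is, $\hat\varphi=|\det D\Phi_{x,r}|\,\varphi\circ\Phi_{x,r}$. Lemma 3.1 applies to $\hat\varphi$ with a fixed $C_1$. For any $b$ it gives mean-zero functions $\psi,v$, supported in $B(x,C_2Rr)$ with $C_2\ge1$, whose $\|\cdot\|_{r,3}$ norms are at most $CR^Cr^{-Q}$.

Let $n_R$ be the least integer with $\rho^{1-n_R}\ge C_2R$, so that $\rho^{-n_R}\asymp R$. Put $i=k-n_R$. By Lemma 2.1,
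$$\varphi=R^{-\gamma_0}\psi-Rr^2L_b^{Rr}v+e,\qquad |e|\le C_Rr^{\delta-Q}\,1_{B(x,r_i)}.$$
For $\alpha<2$, this comparison uses the formula $\int_{-t}^t(t-|s|)(X_\theta^2v)\circ e^{sX_\theta}\,ds$ for the second difference.

Choose $b=a_i(z,\cdot)$ with $z\in B(x,r_i)$. Then $\langle\varphi,\mu\rangle=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
$$\begin{aligned}\mathrm I&=R^{-\gamma_0}\langle\psi,\mu\rangle,&\mathrm{II}&=Rr^2\langle(L_a^{r_1}-L_a^{Rr})v,\mu\rangle,\\ \mathrm{III}&=Rr^2\langle(L_a^{Rr}-L_b^{Rr})v,\mu\rangle,&\mathrm{IV}&=\langle e,\mu\rangle-Rr^2\langle L_a^{r_1}v,\mu\rangle.\end{aligned}$$
We bound each term independently of $y_1,y_2$ and then average over $z$.

### Step 4. The terms I and II

Assign to a jump of length $\ell\in(Rr,r_1]$ the least $n\ge n_R$ with $\ell\le r_{k-n+1}$. Then $n\le k$. The jumps of class $n$ have total weight
$$CRr^2\int\frac{d\ell}{\ell^3}\le CR\rho^{2n}\le C\rho^n.$$
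Assign the term I to the class $n_R$.

Thus $\mathrm I+\mathrm{II}$ is a superposition of terms $\pm\langle\zeta,\sigma\rangle$, in which class $n$ has total weight at most $C\rho^{\gamma_0n}$. Here $\sigma$ is $\mu$ or $a(\cdot,\theta)\mu$, with $\theta$ distributed according to $\nu$. The function $\zeta$ is $\psi$ or $v\circ T$, where $T$ is a jump or the identity. For $\zeta=\psi$ put $T=\mathrm{id}$.

Let $h=k-n$. The function $\zeta$ has mean zero, since $T$ preserves volume, and it is supported in $B(x,r_h)$. The map $T$ has bounded $C^1$ norm in the chart $\Phi_{x,r_h}$, so $\operatorname{Lip}_d\zeta\le C\rho^{-Cn}r^{-Q-1}$. Hence there is an integer $M_0\ge1$, independent of $R$, such that $l=k+M_0n$ satisfies $r_h^Qr_l\operatorname{Lip}_d\zeta\le C$.

Apply (4.4) with $g_j=P_j\sigma$ and $c=g_k(x)$:
$$|\langle\zeta,\sigma\rangle|\le\int\big|g_l(T^{-1}T_{r,\xi}x)-g_k(x)\big|\,W_b(d\xi)+C\sum_{j>l}\rho^{j-l}\operatorname*{avg}_{B(x,2r_h)}|g_j-g_k(x)|.$$
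Averaging over $B(x,2r_h)$ is an $h$-admissible kernel. So is the kernel obtained by averaging the first term over $z$. Indeed, for $\chi\ge0$,
$$\int\operatorname*{avg}_{z\in B(x,r_i)}\int\chi(T^{-1}T_{r,\xi}x)\,W_{a_i(z)}(d\xi)\,dx\le Cr_i^{-Q}\int dz\int_{B(z,2r_i)}\chi\circ T^{-1}\le C\int\chi,$$
as one sees by integrating first in $x$.

Now use (4.6), (4.11) and $g_k\asymp f_k$. The averaged bound $U_1(x)$ for $|\mathrm I|+|\mathrm{II}|$ satisfies
$$(p-1)\int\omega(U_1,f_k)\le C\sum_{n=n_R}^k\sum_{j\ge0}\rho^{\gamma_0n+j}\,(F_{k+M_0n+j}-F_{k-n}). \tag{4.13}$$

### Step 5. The terms III and IV

The function $\zeta_\theta=Rr^2D_\theta^{Rr}v$ is supported in $B(x,r_i)$, and $\|\zeta_\theta\|_{r,1}\le C_Rr^{-Q}$. Apply (4.4) with $h=i$, $l=k$, $c=0$ and $\sigma=(a(\cdot,\theta)-b(\theta))\mu$. Integrating in $\theta$ and using (4.3) gives
$$|\mathrm{III}|\le C_R\sum_{j\ge k}\rho^{j-k}\Theta_{ij}(z).$$
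Let $U_2(x)$ be the average of the right side over $z\in B(x,r_i)$. Apply (4.7) to that whole right side, with $c'=f_k(x)$ and $c=f_i(z)$. Then (4.6), (4.10) and (4.12) give
$$(p-1)\int\omega(U_2,f_k)\le C_R(p-1)\sum_{j\ge k}\rho^{j-k}(F_j-F_i)+CR^{-1}(F_k-F_i). \tag{4.14}$$

By (4.1),
$$|\mathrm{IV}|\le U_3(x):=C_R\,\rho^{\delta k}r^{-Q}(\mu+\sigma_r)(B(x,r_i)).$$
We have $\|U_3\|_1\le C_R\rho^{\delta k}$ and $\|U_3\|_\infty\le C_Rr^{-Q}$. If $Q(p-1)\le\delta/2$, it follows that
$$\int\omega(U_3,f_k)\le\int U_3^p\le C_R\,\rho^{\delta k/2}r_0^{-Q(p-1)}. \tag{4.15}$$

### Step 6. Summation

We have $O_k\le U_1+U_2+U_3$. Insert (4.13)–(4.15) into (4.9) and expand the differences of $F$ into increments. An increment $F_{l+1}-F_l$ occurs in a term of (4.13) only if $|l-k|\le M_0n+j$. With $\gamma_2=\gamma_0/(4M_0)$ we obtain, for $k\ge k_R$,
$$E_{k+1}-E_k\le\epsilon\sum_{l\ge0}\rho^{\gamma_2|l-k|}(F_{l+1}-F_l)+C_R\,\rho^{\delta k/2}r_0^{-Q(p-1)}, \tag{4.16}$$
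where $\epsilon=CR^{-\gamma_0/2}+C_R(p-1)$.

Fix $k_*$ and let $t_k=\min(1,\rho^{\gamma_2(k-k_*)/2})$, so that $t_k/t_l\le\rho^{-\gamma_2|k-l|/2}$. Assume $Q(p-1)<\gamma_2/2$. By (4.5),
$$\mathbf E:=E_0+\sum_{k\ge0}t_k(E_{k+1}-E_k)=\sum_{k\ge1}(t_{k-1}-t_k)E_k$$
is finite. The second expression shows that the corresponding quantity for $F$ satisfies $\mathbf F\le C\mathbf E$.

Multiply (4.16) by $t_k$ and sum, using (4.5) for $k<k_R$:
$$\mathbf E\le C\epsilon\,\mathbf E+C_Rr_0^{-Q(p-1)}.$$
Choose $R$ large, and then $p$ close to $1$, so that $C\epsilon\le1/2$. Then $E_{k_*}\le\mathbf E\le Cr_0^{-Q(p-1)}$ for every $k_*$. Since $f_k\to\mu$ weakly, Proposition 4.1 follows. ∎

### Proof of Theorem A

Normalize $M+\mu(\mathbb R^n)=1$. Write lifted points as $(x,y)$. Take $0\le\chi\in C_c^\infty(\mathcal V\cap\mathrm{pr}^{-1}\Omega)$ and put $\tilde\mu=\chi\cdot(\mu\otimes dy)$. For a test function $v$ let $V(x)=\int\chi v\,dy$. By hypothesis, $\langle LV,\mu\rangle$ is the integral of $v$ against a measure of bounded mass. It is therefore negligible for $r_0=r_*$.

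The lifted flow $T_t$ of $X_\theta$ maps fibres diffeomorphically onto fibres. Hence
$$V(e^{tX_\theta}x)=\int c_t\;v\circ T_t\,dy,$$
where $c_t(x,y)$ is smooth in all variables, is supported in a fixed compact set for $|t|\le1$, and satisfies $c_0=\chi$.

For $\alpha<2$, the jump part of $\langle LV,\mu\rangle-\langle Lv,\tilde\mu\rangle$ therefore has integrand $a$ times
$$(c_t-c_0)(v\circ T_t-v\circ T_{-t})+(c_t+c_{-t}-2c_0)\,v\circ T_{-t}.$$
This satisfies (4.2). The drift, and the diffusion when $\alpha=2$, give errors bounded by $Cr^{-1}\|v\|_{r,1}$ on $\operatorname{supp}v$. These are negligible too.

Proposition 4.1, applied to a fixed multiple of $\tilde\mu$, gives $\|\tilde\mu\|_p\le C$. Covering $\overline\Omega$ by finitely many sets $\mathrm{pr}\,\mathcal V$ proves the theorem. ∎

Hörmander's condition is open. We may therefore take $p$ such that Theorem A holds on a neighbourhood of $\overline\Omega$.

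## 5. Green measures

**Lemma 5.1.** Let $U=\Omega$ in the original space, or let $U\Subset\mathcal V$ be open in the lifted space. For $x\in U$ and $T>0$ there are compactly supported measures $\mu\ge0$ on $\overline U$ and $\pi\ge0$ on $U^c$, of total mass $1$, such that
$$\varphi(x)=\int(\varphi-TL\varphi)\,d\mu+\int\varphi\,d\pi\qquad(\varphi\in C^2). \tag{5.1}$$
If $\alpha=2$, then $\pi$ is supported on $\partial U$. In the original space, $T\|\mu\|_p\le C(1+T\|\mu\|_1)$. In the lifted space, with $T=r^2$ and $r\le r_*$, we have $\|\mu\|_p\le Cr^{-Q/q}$.

*Proof.* First let $a$ be continuous in $x$. Let $\tilde U$ be the compact set of points within one jump of $\overline U$, with $\tilde U=\overline U$ if $\alpha=2$. The maximum principle gives
$$\varphi(x)\le\max\Big\{\max_{\overline U}(\varphi-TL\varphi),\ \max_{\tilde U\setminus U}\varphi\Big\}.$$
So $(\varphi-TL\varphi,\varphi)\mapsto\varphi(x)$ is a well-defined functional on a subspace of $C(\overline U\sqcup(\tilde U\setminus U))$. It has norm one and takes the constant $1$ to $1$. The Hahn–Banach theorem gives (5.1).

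Since $T\langle L\varphi,\mu\rangle=\langle\varphi,\mu+\pi-\delta_x\rangle$, the bounds follow from Theorem A and Proposition 4.1.

For general $a$, mollify in $x$. This preserves the hypotheses, and $L_\varepsilon\varphi\to L\varphi$ in $L^q(\overline U)$. Pass to a weak limit of $\mu_\varepsilon$ in $L^p$ and a weak limit of $\pi_\varepsilon$. ∎

**Proof of Theorem B(1).** Formula (5.1) for $w$ gives $T\|\mu\|_1\le2\|w\|_\infty$. Hence $T\|\mu\|_p\le C(1+\|w\|_\infty)$. Apply (5.1) to $u$ and let $T\to\infty$. ∎

The next lemma is a dual form of Bony's propagation of maxima [B].

**Lemma 5.2.** Suppose either that $\alpha=2$ and $U$ is open, or that $\alpha<2$, $U=G$ and $L=\mathcal L_a^\infty$. Let $\mu\ge0$ be a finite measure on $U$, and let $x_0\in U$. Assume
$$\int(\varphi-L\varphi)\,d\mu=\varphi(x_0)\qquad(\varphi\in C_c^2(U)).$$
Then $F=\operatorname{supp}\mu$ contains $x_0$. Within $U$, it is invariant under the flows of $\pm X_\theta$, $\theta\in\operatorname{supp}\nu$, and under the forward flow of $X_0$. If $\alpha=2$, all $\theta\in\mathbb R^m$ are allowed.

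*Proof.* For $\varphi\ge0$ we have
$$\int(L\varphi-\varphi)\,d\mu=-\varphi(x_0)\le0. \tag{5.2}$$
If $\varphi\ge0$ is supported off $F$, the integrand is nonnegative on $F$. This shows that $x_0\in F$. For $\alpha<2$ it also shows that almost every jump from $F$ lands in $F$. By continuity, every jump with $\theta\in\operatorname{supp}\nu$ does.

Suppose that an open Euclidean ball with centre $x_1$ misses $F$ and has $x\in F$ on its boundary. Put
$$\psi(y)=|x-x_1|^2-|y-x_1|^2-|y-x|^2 .$$
Then $\psi(x)=0$ and $\psi(y)\le-|y-x|^2$ on $F$. The Bony–Brezis theorem [B, Br] says that $F$ is forward invariant under a smooth field $X$ if $X\psi(x)\le0$ in every such situation.

*The case $\alpha=2$.* There is no function $\psi_1$ that vanishes at $x$ and, near $x$, is $C^2$, is negative on $F\setminus\{x\}$ and satisfies $L\psi_1\ge c>0$. Otherwise $\varphi=(\psi_1+\varepsilon)_+^3$, cut off away from $x$, would satisfy
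$$L\varphi-\varphi\ge(3c-\varepsilon)\,\varphi^{2/3}\quad\text{on }F$$
for small $\varepsilon$, contradicting (5.2).

Taking $\psi_1=\psi+A\psi^2$ with $A$ large shows that $X_\theta\psi(x)=0$ for all $\theta$. So $F$ is invariant under all $X_\theta$. Next, for small $z_0,\varepsilon_1>0$, take
$$\psi_1(y)=\max_{|z|\le z_0}\big(\psi(e^{X_z}y)-\varepsilon_1|z|^2\big).$$
At $y=x$ the maximum is attained only at $z=0$ and is nondegenerate. So $\psi_1$ is smooth near $x$ and $d\psi_1(x)=d\psi(x)$. By invariance, $\psi_1<0$ on $F\setminus\{x\}$ near $x$. Also $\psi_1(e^{tX_\theta}x)\ge-\varepsilon_1t^2$ for unit $\theta$, so $X_\theta^2\psi_1(x)\ge-2\varepsilon_1$. If $X_0\psi(x)>0$, a small $\varepsilon_1$ gives $L\psi_1\ge c>0$ near $x$, which is impossible.

*The case $\alpha<2$.* Take $\psi_1=\max(\psi,-\varepsilon_1)$. Its second differences at $x$ are at least $-\min(Ct^2,2\varepsilon_1)$. So $X_0\psi(x)>0$ again implies $L\psi_1\ge c>0$ near $x$ when $\varepsilon_1$ is small. By convexity, $\varphi=(\psi_1+\varepsilon)_+^3\in C_c^2$ then contradicts (5.2) for small $\varepsilon<\varepsilon_1$. ∎

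We will use the following compactness fact. If $\mu_j\to\mu$ vaguely and $\lambda\le a_j\le\Lambda$, then a subsequence of $a_j(x,\theta)\,\mu_j\otimes\nu$ converges vaguely to $\bar a\,\mu\otimes\nu$, with $\lambda\le\bar a\le\Lambda$.

## 6. Hölder and Harnack estimates

Work in a small ball $B\Subset\mathcal V$ of radius $r_0$. Let $u\in C^2$ be nonnegative everywhere. If $\alpha=2$, nonnegativity on $\overline B$ suffices. Put
$$\varepsilon=r_0^{2-Q/q}\|(Lu)^+\|_{L^q(\overline B)}.$$
All radii below are at most $r_0$. Let $\mu_{x,r}$ be the measure of Lemma 5.1 for $U=B$ and $T=r^2$. Then
$$u(x)\ge\int u\,d\mu_{x,r}-C\varepsilon. \tag{6.1}$$

Choose $g_0\in G$ and a bounded open neighbourhood $\mathcal O$ of $g_0$ with $\overline{\mathcal O}\subset\Sigma$. After a dilation, $\Phi_{y,r}(\pm\mathcal O)\subset B(y,r)$. Put $y_r^-=\Phi_{y,r}(-g_0)$. By Lemma 2.1 there is $c_1\in(0,1)$ such that
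$$B^-(y,r):=B(y_r^-,c_1r)\subset\Phi_{y,r}(-\mathcal O)\subset B(y,r).$$

**Lemma 6.1.**

1. There is $\eta_0>0$ such that, if $u\ge h$ on a fraction at least $1-\eta_0$ of $B(y,r)\subset B$, then $u\ge h/2-C\varepsilon$ on $B(y,r/2)$.
2. For each $\eta\in(0,1)$ there are $H_\eta,c_\eta>0$ such that, if $r\le c_\eta$ and $B(y,H_\eta r)\subset B$, then
$$\inf_{B^-(y,r)}u\ge c_\eta\inf_{B(y,\eta r)}u-C\varepsilon.$$

*Proof.* (1) Let $x\in B(y,r/2)$. Test (5.1) with a cutoff supported in $B(x,r/2)$. This gives $\mu_{x,cr}(B(y,r))\ge1-Cc^2\ge3/4$ for a small fixed $c$. By the $L^p$ bound, the set $\{u<h\}\cap B(y,r)$ has $\mu_{x,cr}$-measure at most $C\eta_0^{1/q}$, which is at most $1/4$ for small $\eta_0$. Now use (6.1).

(2) It suffices to show that $\mu_{x,r}(B(y,\eta r))\ge c_\eta$ for $x\in B^-(y,r)$. For such $x$ we have $y=\Phi_{x,r}(\xi)$ with $\xi\in\mathcal O$.

If the bound fails, take a sequence of counterexamples with $r\to0$, $H_\eta\to\infty$, $\xi\to\xi_\infty$ and measures of $B(y,\eta r)$ tending to zero. Pull the measures back by $\Phi_{x,r}$ and pass to a vague limit $\mu$ on $G$. This limit vanishes near $\xi_\infty\in\Sigma$.

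We pass to the limit in (5.1) for $\varphi\circ\Phi_{x,r}^{-1}$, where $\varphi\in C_c^\infty(G)$. Lemma 2.1 and (1.3) handle the local terms and the jumps of length at most $Rr$. Longer jumps contribute $O(R^{-2})$. Letting $R\to\infty$ gives
$$\int(\varphi-\mathcal L_{\bar a}^\infty\varphi)\,d\mu=\varphi(0).$$
By Lemma 5.2, $\Sigma\subset\operatorname{supp}\mu$. This is a contradiction. ∎

**Lemma 6.2 (ink spots).** There are $M>2$ and $c_3>0$ with the following property. Let $E$ be open. Suppose that for every $x\in E$, the density of $E$ in $B(x,s)$ is less than $1-\eta_0$. For $x\in E$, let $r_x$ be the largest radius $2^{-j}s$, $j\ge1$, at which the density is at least $1-\eta_0$. Then
$$P=\bigcup_{x\in E}\ \bigcup_{2r_x\le\varrho\le Mr_x}B^-(x,\varrho)$$
satisfies $|P|\ge(1+c_3)|E|$.

*Proof.* Let $U=\bigcup_{x\in E}B(x,2r_x)\supset E$. A fraction at least $\eta_0$ of each of these balls lies outside $E$. Vitali's lemma gives $|U|\ge(1+c\eta_0)|E|$.

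Let $W_\varrho=\{y:\ c_1\varrho/2\le d(y,P^c)\le2\varrho\}\subset P$. Take $z\in B(x,2r_x)\setminus P$ and $\varrho\in[2r_x,Mr_x]$. The ball concentric with $B^-(x,\varrho)$ and of half its radius lies in $W_\varrho\cap B(z,2\varrho)$. By Fubini's theorem,
$$|U\setminus P|\log\frac M2\le C\int_{U\setminus P}\int_0^{Ms}\frac{|W_\varrho\cap B(z,2\varrho)|}{\varrho^Q}\,\frac{d\varrho}\varrho\,dz\le C\int_0^{Ms}|W_\varrho|\,\frac{d\varrho}\varrho\le C|P|.$$
Thus $|U|\le(1+C/\log(M/2))\,|P|$, with $C$ independent of $M$. Take $M$ large. ∎

**Proposition 6.3 (weak Harnack inequality).** There are $H,C,c_2,p_0>0$ such that, for small $r$ and $B=B(y,Hr)$,
$$\Big(\operatorname*{avg}_{B(y,c_2r)}u^{p_0}\Big)^{1/p_0}\le C\Big(\inf_{B(y_r^-,c_2r)}u+\varepsilon\Big).$$

*Proof.* By Lemma 2.1, choose $c_2$ so small that $B(y_r^-,c_2r)\subset B^-(y',r)$ whenever $d(y,y')\le3c_2r$. Only three fixed values of $\eta$ are used below, and we take $H$ large enough for all of them.

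Suppose that $\{u>h\}$ has density $\vartheta>0$ in $B(y,c_2r)$. Put $J=\lceil C\log(2/\vartheta)\rceil$, with $C$ large, and $s=c_2r/(MJ)$. We claim that, for a fixed $c_*>0$,
$$\inf_{B(y_r^-,c_2r)}u+\varepsilon\ge c_*^Jh. \tag{6.2}$$
We may assume $\varepsilon\le c_*^Jh$. The argument uses at most $CJ$ successive applications of Lemma 6.1, so for small $c_*$ all the errors $C\varepsilon$ can be absorbed.

For a small fixed $c$, let
$$E_j=\{u>c^jh\}\cap B(y,c_2r+jMs).$$
Suppose $E_j$ satisfies the hypothesis of Lemma 6.2. Then Lemma 6.1(1), followed by Lemma 6.1(2) with $\eta=1/(2M)$, gives $P\subset E_{j+1}$. Hence $|E_{j+1}|\ge(1+c_3)|E_j|$. By the choice of $J$, this cannot happen for all $j<J$. So some $E_j$ has density at least $1-\eta_0$ in a ball of radius $s$ centred in $B(y,2c_2r)$. On the concentric ball of radius $s/2$ we get $u\ge c^Jh/4$.

By Lemma 6.1(2) with $\eta=c_1/2$, a lower bound on a ball of radius $t$ passes to a ball of radius $2t$, at the cost of a fixed factor. The centre moves by at most $2t/c_1$. Repeat this as long as $t\le c_1c_2r/4$. It takes at most $CJ$ steps and moves the centre by at most $c_2r$ in total. A final application at scale $r$, with $\eta=c_1c_2/4$, proves (6.2).

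Since $c_*^J\ge c\vartheta^C$, (6.2) gives $\vartheta\le C((\inf u+\varepsilon)/h)^{1/C}$, with the same infimum. Integrating in $h$ proves the proposition. ∎

### Proof of Theorem B(2)

Lift $u$. Fix $B(x,t_0)\Subset\mathcal V\cap\mathrm{pr}^{-1}\Omega$ with $t_0$ small, and put $\mathcal N=2\|u\|_\infty+\|Lu\|_{L^q(B(x,t_0))}$. We prove by induction that
$$\operatorname*{osc}_{B(x,\vartheta^kt_0)}u\le\vartheta^{\gamma k}\mathcal N, \tag{6.3}$$
where $\vartheta$ is small and $\gamma\le1$ satisfies $\vartheta^\gamma\ge1/2$. The case $k=0$ is clear.

Assume (6.3) up to $k$. Put
$$t=\vartheta^kt_0,\qquad v=\frac{u-\inf_{B(x,t)}u}{\vartheta^{\gamma k}\mathcal N},\qquad r=\frac{\vartheta t}{c_2},\qquad y=\Phi_{x,r}(g_0).$$
Then $y_r^-=x$, and $0\le v\le1$ on $B(x,t)$. Replacing $v$ by $1-v$ if necessary, we may assume that $v\ge1/2$ on at least half of $B(y,c_2r)$.

By the induction hypothesis, a jump of length $\ell\ge t/4$ from $B(x,t)$ lands where $|v|\le C\ell/t$. Let $0\le\chi\le1$ be smooth, supported in $B(x,t)$ and equal to $1$ on $B(x,t/2)$. Then $\chi v\ge0$ everywhere, and on $B(x,t/4)$,
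$$|L(\chi v)-Lv|\le C\int_{t/4}^\infty\frac\ell t\,\frac{d\ell}{\ell^3}\le Ct^{-2}.$$

For small $\vartheta$ we have $\overline{B(y,Hr)}\subset B(x,t/4)$. Proposition 6.3 applies to $\chi v$ with
$$\varepsilon\le C(r/t)^2+Cr^{2-Q/q}\vartheta^{-\gamma k}\le C\vartheta,$$
where we used $q\ge Q$. Fix $\vartheta$ small. Then $v\ge c$ on $B(x,\vartheta t)$. Choosing $\gamma$ so that also $\vartheta^\gamma\ge1-c$ completes the induction.

Finally, use $d(x,y)\le C|x-y|^{1/w_*}$, restrict to the original variables, and cover $K$ by finitely many such balls. The exponents come from a fixed finite family of lifts covering $\overline\Omega$, so they do not depend on $K$. ∎

### Proof of Theorem C

We first prove a local maximum principle. Let $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. Put $\varphi=\chi^ku^2$, where $k\ge4$, and $S=\sup\varphi$. Cauchy–Schwarz absorbs the first derivatives of $u$ and gives
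$$\varphi-L\varphi\le C_k\chi^{k-2}u^2+2\chi^ku|Lu|.$$
Lemma 5.1 with $T=1$ yields
$$S\le CS^{1-2/k}\|u\|_{L^{4q/k}(\operatorname{supp}\chi)}^{4/k}+CS^{1/2}\|Lu\|_{L^q(\Omega)}.$$
For $k\ge4q/p_0$ we conclude that
$$\sup_{\{\chi=1\}}u\le C\big(\|u\|_{L^{p_0}(\operatorname{supp}\chi)}+\|Lu\|_{L^q(\Omega)}\big). \tag{6.4}$$

Let $y\in K$. Apply Proposition 6.3 at a lift of $y$, in a ball whose closure projects into $\operatorname{int}\mathcal A$. Together with (6.4), this gives a neighbourhood $V$ of $y$ and a nonempty open set $V^-\subset\mathcal A$, both independent of $a$ and $u$, such that
$$\sup_Vu\le C\big(\inf_{V^-}u+\|Lu\|_{L^q(\Omega)}\big).$$

Let $\mu$ be the measure of Lemma 5.1 for $U=\Omega$, $x=x_0$ and $T=1$. Then $\mu(V^-)\ge c>0$ uniformly in $a$. Otherwise a vague limit of such measures would satisfy the hypothesis of Lemma 5.2 and vanish on $V^-$, although its support contains $\mathcal A$.

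Formula (5.1) now gives
$$c\inf_{V^-}u\le u(x_0)+C\|Lu\|_{L^q(\Omega)}.$$
Covering $K$ by finitely many sets $V$ finishes the proof. ∎
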